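\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dens}[2]{\left\langle #1 \right\rangle_{#2}}

\title[Maximal Functions of $\ell^q$ Balls]{Weak Type Bounds for Maximal Functions of $\ell^q$ Balls via the Divisible Sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the weak type $(1,1)$ constant of the centered maximal operator associated with the $\ell^q$ ball in $\R^n$, as the dimension grows. For $q\neq 2$, the best published upper bound is the estimate $O(n\log n)$ of Stein and Str\"omberg. We show that for the cross-polytope ($q=1$) the constant is $O((\log n)^8)$. Its growth exponent is therefore zero, whereas the constant for its polar body, the cube, is known to grow at least like $n^{1/4}$. For every $1\le q<\infty$ we obtain the bound $O(\sqrt n\,(q\log n)^{20})$. The proofs run a divisible sandpile in space and time, driven by a random walk that changes about one coordinate per step. The sites that topple form a small exceptional set, and the mass that comes to rest cannot concentrate on a thin shell.
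\end{abstract}

\maketitle

\section{Introduction}

\subsection{Averages over Convex Bodies}

For a symmetric convex body $B\subset\R^n$, the centered maximal function of $f\in L^1(\R^n)$ is
\[ M_Bf(x)=\sup_{r>0}\frac{1}{|rB|}\int_{rB}|f(x-z)|\,dz . \]
Stein and Str\"omberg \cite{SS} studied its \emph{weak type constant} $c(B)$, the least number such that
\[ |\{M_Bf>\lambda\}|\le c(B)\,\|f\|_1/\lambda \]
for all $f$ and all $\lambda>0$. They proved that every $B$ satisfies
\begin{equation}\label{ss} c(B)\le Cn\log n, \end{equation}
and that the logarithm can be dropped for the Euclidean ball. Throughout the paper $n\ge3$, and $C$ denotes an absolute constant whose value may change from line to line. Two questions are raised in \cite{SS}: whether the constant for the Euclidean ball is bounded in $n$, and what happens for other bodies. We consider the second question for the balls
\[ B_q^n=\{z\in\R^n:\|z\|_q\le1\}. \]

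On $L^p$ with $p>1$ these bodies all behave alike. Dimension-free bounds were proved by M\"uller \cite{Muller} for $q<\infty$ and by Bourgain \cite{Bourgain} for the cube. At $p=1$ the situation is different. Aldaz \cite{Aldaz} showed that $c(B_\infty^n)\to\infty$, Aubrun \cite{Aubrun} gave a rate, and Iakovlev and Str\"omberg \cite{IS} proved that $c(B_\infty^n)$ is at least a constant times $n^{1/4}$. In the other direction, Spector and Stockdale \cite{SpSt} recently showed that $c(B_2^n)\le C\sqrt n\log n$; see also \cite{Leb} for further work on the Euclidean case.

Both Euclidean improvements of (\ref{ss}) just quoted, in \cite{SS} and \cite{SpSt}, rest on the heat semigroup. Naor and Tao \cite{NT} showed that the order $n\log n$ is sharp among Ahlfors--David regular metric spaces, so an improvement has to use the geometry of the norm. They point out that the link with a semigroup does not appear to be available for general norms. To our knowledge, no published bound improves the power of $n$ in (\ref{ss}) for any $q\ne2$.

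Our first result determines the power for the cross-polytope.

\begin{theorem}\label{cross}
For all $n\ge 3$,
\[ c(B_1^n)\le C(\log n)^8 . \]
\end{theorem}

Since $c(B)\ge1$, it follows that $\log c(B_1^n)/\log n\to0$. Thus the weak type constants of a body and its polar can differ by a power of the dimension. Our second result halves the power in (\ref{ss}) for every finite $q$.

\begin{theorem}\label{general}
For all $n\ge3$ and $1\le q<\infty$,
\[ c(B_q^n)\le C\sqrt n\,(q\log n)^{20}. \]
\end{theorem}

For $q=2$ this is slightly weaker than \cite{SpSt}. The constant $C$ does not depend on $q$, so $q$ may grow with $n$. For example, $q=(\log n)^2$ gives bodies within a factor $1+o(1)$ of the cube whose constants are at most $n^{1/2+o(1)}$.

Note that Theorem~\ref{cross} does not decide whether $c(B_1^n)$ is bounded, and Theorem~\ref{general} does not identify the correct power for $1<q<\infty$. We have not tried to optimize the exponents $8$ and $20$.

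\subsection{A Sandpile in Space and Time}

Most of the volume of $B_q^n$ lies in a thin shell. After rescaling, its uniform measure is comparable to the probability density proportional to $e^{-\|z\|_q^q}$, restricted to a short interval of values of $\|z\|_q^q$ and multiplied by about $\sqrt n$. Discarding the restriction costs a factor $\sqrt n$; for $q=2$ this is the main loss in \cite{SpSt}. To keep the restriction, we first separate off the mass that lies at too high a density.

For this we use the \emph{divisible sandpile} of Levine's thesis \cite{Levine} and of Levine and Peres \cite{LP}. In that model every site keeps mass up to a fixed capacity and passes the excess to its neighbors. The basic observation of \cite{Levine} is that the \emph{odometer}, the mass emitted from each site, solves an obstacle problem. We run the model on layers $\{t\}\times\R^n$, $t=0,\dots,T$, sending the excess from each layer to the next.

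Let $P_1,\dots,P_T$ be convolutions with probability measures on $\R^n$. Place a probability density $\sigma$ on layer $0$, and fix a capacity $\lambda>0$. The mass $\nu_t$ retained and the mass $u_t$ emitted on layer $t$ are
\begin{equation}\label{sandpile}
\nu_t=\min(P_tu_{t-1},\lambda),\qquad u_t=(P_tu_{t-1}-\lambda)_+ ,
\end{equation}
where $P_0u_{-1}$ stands for $\sigma$. Call a sequence $\varphi=(\varphi_t)$ \emph{superharmonic} if $\varphi_0\ge0$ and $\varphi_t\ge P_t\varphi_{t-1}$ for $t\ge1$, and define the \emph{obstacle}
\[ \gamma_t=\lambda(t+1)-P_t\cdots P_1\sigma . \]
The following is the space-time form of \cite[Lemma~1.1.1]{Levine}.

\begin{lemma}\label{obstacle}
The odometer is $u=\varphi-\gamma$, where $\varphi$ is the least superharmonic majorant of $\gamma$. The projection $\Omega=\bigcup_t\{u_t>0\}$ of the noncoincidence set satisfies $|\Omega|\le1/\lambda$.
\end{lemma}

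\begin{proof}
Put $\varphi=u+\gamma$. Since $P_t\gamma_{t-1}=\gamma_t-\lambda$, equation (\ref{sandpile}) says that $\varphi_0=\max(0,\gamma_0)$ and $\varphi_t=\max(P_t\varphi_{t-1},\gamma_t)$. By induction on $t$, this is the least superharmonic majorant. Mass is conserved, so $\sum_t\int\nu_t\le1$. Since $\nu_t=\lambda$ on $\{u_t>0\}$, the bound on $|\Omega|$ follows.
\end{proof}

In our application $P_t$ is one step of a random walk, and $t$ also indexes the radius. A single set $\Omega$ then serves for all radii. Outside $\Omega$, all the mass that contributes to an average has already been retained, at density at most $\lambda$.

The bound $\nu_t\le\lambda$ is used twice. First, it implies that mass retained $m$ steps ago cannot distinguish a thin shell from one of thickness about $\sqrt m$ (Lemma~\ref{oscillatory}). Second, it reduces the remaining terms to functions bounded by $n^2\lambda$. For such functions an $L^p$ maximal inequality with $p=1+1/\log n$ gives a weak type bound, at the cost of a logarithm.

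The scheme (\ref{sandpile}) is closely related to the filling scheme of Chacon and Ornstein \cite{CO} and Rost \cite{Rost}, and the continuum divisible sandpile is known in potential theory as partial balayage \cite{GS}. The idea of using partial balayage in place of the Calder\'on--Zygmund decomposition to control the dependence on dimension is due to Ouyang, Spector and Stockdale \cite{OSS}, who treated the Riesz transforms. It is also the starting point of \cite{SpSt}. Those papers apply an elliptic obstacle problem to $f$ itself. Here the obstacle problem is posed along the walk, and the walk is a jump process chosen to suit the norm.

\section{Random Walk Estimates}\label{walk}

In this section we state a maximal inequality for thin shells, Theorem~\ref{shells}, and collect the facts about random walk needed for it. The inequality is proved in section~\ref{sandpilesection}, and Theorems~\ref{cross} and~\ref{general} are deduced from it in section~\ref{balls}.

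\subsection{Thin Shells}\label{setting}

Fix an integer $1\le T<n$ and a number $b$ with $20\log n\le b\le n$. Let $\kappa_1,\dots,\kappa_T$ be symmetric probability measures on $\R$. Let $Z_0$ be a random vector in $\R^n$ with i.i.d.\ coordinates. To obtain $Z_t$ from $Z_{t-1}$, let each coordinate independently make a Poisson$(1/n)$ number of independent jumps with law $\kappa_t$. We write $Z_{t,i}$ for the $i$-th coordinate of $Z_t$. For $s\le t$, let $P_{s,t}$ be convolution with the law of $Z_t-Z_s$, and let $P_t=P_{t-1,t}$.

Fix a Borel function $\psi:\R\to[0,b]$, and set
\[ N(z)=\sum_{i=1}^n\psi(z_i),\qquad a_t=\EE N(Z_t),\qquad R_t=N(Z_t)-a_t . \]
We assume that a single jump increases $\psi$ on average: whenever $0\le s<t\le T$ and $v$ has law $\kappa_t$ and is independent of $Z_s$,
\begin{equation}\label{drift}
\EE\big[\psi(Z_{s,1}+v)-\psi(Z_{s,1})\big]\ge 1/b .
\end{equation}
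For $f\ge0$ and $\delta\in\R$, define the shell average
\[ S_t^\delta f(x)=\EE\big[f(x-Z_t)\,\one_{\{|R_t-\delta|\le 2b\}}\big]. \]

\begin{theorem}\label{shells}
Assume (\ref{drift}), and let $1\le D\le n$. For every probability density $f$ on $\R^n$ and every $\lambda>0$, there exists $\delta\in[0,D]$ such that
\[ \Big|\Big\{\max_{0\le t\le T}D\,S_t^\delta f>66\,b^7\lambda\Big\}\Big|\le \frac C\lambda . \]
\end{theorem}

In the applications $b$ is a power of $q\log n$ and $D$ is close to $\sqrt n$. The factor $D$ then makes up for the thinness of the shell.

\subsection{Basic Estimates}

The deviation bounds needed for Theorem~\ref{shells} all come from one case of Bernstein's inequality.

\begin{lemma}\label{bernstein}
Let $m\ge1$, and let $V_1,\dots,V_n$ be independent random variables with $|V_i|\le b$ and $\sum_i\PP(V_i\ne0)\le2m$. Then
\[ \PP\Big(\Big|\sum_i(V_i-\EE V_i)\Big|>b^2\sqrt m\Big)\le2n^{-10}. \]
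\end{lemma}

\begin{proof}
The centered variables are bounded by $2b$ and have total variance at most $2mb^2$. By Bernstein's inequality, the probability is at most
\[ 2\exp\Big(-\frac{b^4m}{4mb^2+\frac43b^3\sqrt m}\Big)\le2e^{-b/2}\le 2n^{-10}. \qedhere \]
\end{proof}

A given coordinate moves between times $s$ and $t$ with probability at most $(t-s)/n$. Hence
\begin{equation}\label{steps} |a_t-a_{t-1}|\le b, \end{equation}
and Lemma~\ref{bernstein} with $V_i=\psi(Z_{t,i})-\psi(Z_{s,i})$ gives
\begin{equation}\label{offset}
\PP\big(|R_t-R_s|>b^2\sqrt{t-s}\big)\le2n^{-10},\qquad s\le t .
\end{equation}

We will also need to consider the jumps of two copies of the walk at once. Fix $s<t$ and put $m=t-s$. Let $\Pi$ be a Poisson process on $\{1,\dots,n\}\times\R$, independent of $Z_s$, whose intensity on each copy of $\R$ is $\frac2n(\kappa_{s+1}+\dots+\kappa_t)$. Call a coordinate $i$ \emph{simple} if it carries exactly one point of $\Pi$, and write $(i,v_i)$ for that point. Say that $z\in\R^n$ is \emph{good for} $\Pi$ if there are at most $4m$ simple coordinates and
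\[ \sum_{i\text{ simple}}\big(\psi(z_i+v_i)-\psi(z_i)\big)\ge\frac m{8b}. \]

\begin{lemma}\label{good}
If $m\ge64b^6$, then $Z_s$ is good for $\Pi$ with probability at least $1-4n^{-10}$.
\end{lemma}

\begin{proof}
Each coordinate is simple with probability $\frac{2m}ne^{-2m/n}$, which lies between $\frac m{4n}$ and $\frac{2m}n$. Given that $i$ is simple, $v_i$ has law $\frac1m(\kappa_{s+1}+\dots+\kappa_t)$. By (\ref{drift}), the sum in the definition, evaluated at $z=Z_s$, has mean at least $m/4b$. The number of simple coordinates has mean at most $2m$. Apply Lemma~\ref{bernstein} to both quantities, noting that $b^2\sqrt m\le m/8b$.
\end{proof}

The next inequality is a case of Rota's theorem \cite{Rota}. Since our walk is not homogeneous in time, we give the short proof.

\begin{lemma}\label{rota}
For $p>1$, $0\le s\le T$ and nonnegative $g\in L^p(\R^n)$,
\[ \Big\|\max_{s\le t\le T}P_{s,t}\,g\Big\|_p\le\frac p{p-1}\|g\|_p . \]
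\end{lemma}

\begin{proof}
Let $(\xi_t)_{t\ge s}$ be the walk with all jump rates halved, started from $\xi_s=0$. Put $Q_tg(x)=\EE g(x+\xi_t)$, so that $P_{s,t}=Q_t^2$. Work under the measure $dx\otimes\PP$. By translation invariance and the symmetry of $\xi_t$, the conditional expectation of $g(x)$ given $x+\xi_t,\dots,x+\xi_T$ is $Q_tg(x+\xi_t)$. So this process is a reverse martingale. Moreover,
\[ \max_tP_{s,t}\,g(x)\le\EE\max_tQ_tg(x+\xi_t). \]
The result follows from Jensen's inequality and Doob's inequality.
\end{proof}

\section{Divisible Sandpile}\label{sandpilesection}

We now prove Theorem~\ref{shells}. Let $Y$ have density $f$ and be independent of the walk, and put $X_t=Y+Z_t$. For a bounded random variable $W$, write $\dens Wt$ for the density of the measure $A\mapsto\EE[W\one_{\{X_t\in A\}}]$. In this notation,
\[ S_t^\delta f=\dens{\one_{\{|R_t-\delta|\le2b\}}}{t}. \]

Run the sandpile (\ref{sandpile}) with $\sigma$ equal to the density of $X_0$. Using independent extra randomness, we attach a stopping time $\tau$ to it. If the walk has not been stopped before time $t$ and $X_t=x$, we stop it with probability $\nu_t(x)/(\nu_t(x)+u_t(x))$, where $0/0=1$. We set $\tau=\infty$ if it is never stopped. The process $X_t$ itself continues to move after time $\tau$. Induction on $t$ gives
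\begin{equation}\label{stopped}
\dens{\one_{\{\tau=t\}}}{t}=\nu_t\le\lambda,\qquad\dens{\one_{\{\tau>t\}}}{t}=u_t .
\end{equation}

\subsection{Oscillatory Estimate}

The following lemma says that, given the position of $X_t$, the value of $N(Z_t)$ for mass retained at time $s$ has almost no structure on scales much smaller than $\sqrt{t-s}$.

\begin{lemma}\label{oscillatory}
Let $s<t$ and $m=t-s$, and suppose that
\[ \frac{4b^2}{\sqrt m}\le|\omega|\le\frac1{2b}. \]
For any Borel function $w:\R^n\to[0,1]$, the function
\[ F=\dens{\one_{\{\tau=s\}}\,w(Z_s)\,e^{\mathrm i\omega N(Z_t)}}{t} \]
satisfies $\|F\|_2^2\le9n^{-10}\lambda$.
\end{lemma}

\begin{proof}
The hypothesis on $\omega$ forces $m\ge64b^6$. Let $\pi_x$ be the conditional law of $Z_s$ given $\tau=s$ and $X_s=x$. The measure $\int\nu_s(x)\pi_x\,dx$ is dominated by the law of $Z_s$. Let $\xi,\xi'$ be independent copies of $Z_t-Z_s$. Since the jumps after time $s$ are independent of the past,
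\[ F(x)=\EE\Big[\nu_s(x-\xi)\int w(z)\,e^{\mathrm i\omega N(z+\xi)}\,\pi_{x-\xi}(dz)\Big]. \]
Expand the square, replace $x$ by $x+\xi$, and write $\eta=\xi-\xi'$. This gives
\begin{equation}\label{square}
\|F\|_2^2=\EE\int\nu_s(x)\nu_s(x+\eta)\iint w(z)w(z')\,e^{\mathrm i\omega(N(z+\xi)-N(z'+\xi'))}\,\pi_x(dz)\,\pi_{x+\eta}(dz')\,dx .
\end{equation}

We construct $\xi$ and $\xi'$ from the process $\Pi$ of Lemma~\ref{good} by tossing a fair coin for each of its points $(i,v)$. On heads we add $ve_i$ to $\xi$, and on tails we add $-ve_i$ to $\xi'$. Because the measures $\kappa_j$ are symmetric, this produces the correct joint law. The difference $\eta$ depends only on $\Pi$. So, given $\Pi$, the coins enter (\ref{square}) only through the exponential, and its average over the coins is a product over coordinates.

For a simple coordinate $i$, the contribution to $N(z+\xi)-N(z'+\xi')$ is $\psi(z_i+v_i)-\psi(z_i')$ on heads and $\psi(z_i)-\psi(z_i'-v_i)$ on tails. These two values differ by
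\[ d_i=\big[\psi(z_i+v_i)-\psi(z_i)\big]+\big[\psi(z_i'-v_i)-\psi(z_i')\big]. \]
Bounding the factors of the other coordinates by $1$, we obtain
\begin{equation}\label{cosines}
\|F\|_2^2\le\EE\int\nu_s(x)\nu_s(x+\eta)\iint\prod_{i\text{ simple}}\Big|\cos\frac{\omega d_i}2\Big|\;\pi_x(dz)\,\pi_{x+\eta}(dz')\,dx .
\end{equation}

Let $-\Pi$ be the process obtained from $\Pi$ by changing the sign of every jump; it has the same law as $\Pi$. Consider first the part of (\ref{cosines}) in which $z$ is not good for $\Pi$. Using $\nu_s(x+\eta)\le\lambda$ and Lemma~\ref{good}, this part is at most $4n^{-10}\lambda$. The same bound holds for the part in which $z'$ is not good for $-\Pi$, by using $\nu_s(x)\le\lambda$ and changing variables to $x+\eta$.

In the remaining part, $\sum d_i\ge m/4b$ and this sum has at most $4m$ terms. By Cauchy--Schwarz, $\sum d_i^2\ge m/64b^2$. Since $|\omega d_i/2|\le\frac12$ and $\cos y\le e^{-y^2/2}$ for $|y|\le\frac12$, the product in (\ref{cosines}) is at most
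\[ \exp\Big(-\frac{\omega^2}8\sum d_i^2\Big)\le e^{-b^2/32}\le n^{-10}. \]
As $\int\nu_s(x)\nu_s(x+\eta)\,dx\le\lambda$, this part contributes at most $n^{-10}\lambda$.
\end{proof}

\subsection{Thick Shells}

Lemma~\ref{oscillatory} will let us replace a thin shell at time $t$ by a thick shell at time $\tau$. We next bound the resulting terms. In what follows, $M$ ranges over the powers of two in $[1,n]$; there are at most $b$ of them. Define
\begin{align*}
W_{s,M}&=\one_{\{\tau=s,\ |R_s-\delta|\le2b^2\sqrt M\}},&
g_{s,M}&=\frac D{\sqrt M}\dens{W_{s,M}}{s},\\
H_{t,M}&=\sum_{s\,:\,M\le t-s+1<2M}P_{s,t}\,g_{s,M},&
H&=\sum_M\max_{0\le t\le T}H_{t,M}.
\end{align*}
All of these depend on $\delta$. The sandpile and the stopping time do not, and this allows us to average over $\delta$.

\begin{lemma}\label{thick}
There exists $\delta\in[0,D]$ such that $|\{H>b^4\lambda\}|\le C/\lambda$.
\end{lemma}

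\begin{proof}
We have
\[ \sum_s\|g_{s,M}\|_1=\frac D{\sqrt M}\,\PP\big(\tau\le T,\ |R_\tau-\delta|\le2b^2\sqrt M\big). \]
The average of the right side over $\delta\in[0,D]$ is at most $4b^2$. We can therefore choose $\delta$ so that
\begin{equation}\label{totalmass} \sum_M\sum_s\|g_{s,M}\|_1\le4b^3. \end{equation}

Fix $M$, and divide the nonnegative integers into consecutive blocks $I$ of length $M$. Write $e(I)$ for the last element of $I$. For each block with $e(I)\le T$, put
\[ g_I=\sum_{s\in I}P_{s,e(I)}\,g_{s,M},\qquad g_I^*=\max_{e(I)\le t\le T}P_{e(I),t}\,g_I . \]
The indices $s$ that occur in $H_{t,M}$ lie in at most two blocks. Each of these blocks has $e(I)\le s+M-1\le t$. Hence $\max_tH_{t,M}\le2\max_Ig_I^*$.

By (\ref{stopped}), $g_I\le D\sqrt M\lambda\le n^2\lambda$. Taking $p=1+1/\log n$, we get
\[ \|g_I\|_p^p\le e^2\lambda^{p-1}\|g_I\|_1 . \]
Since $p/(p-1)\le b$, Lemma~\ref{rota} gives
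\[ \Big\|\max_tH_{t,M}\Big\|_p^p\le2^p\sum_I\|g_I^*\|_p^p\le(2b)^pe^2\lambda^{p-1}\sum_s\|g_{s,M}\|_1 . \]
Now sum over $M$, using H\"older's inequality, (\ref{totalmass}), and the bound $b^{p-1}\le e$. We find that
\[ \|H\|_p^p\le b^{p-1}\sum_M\Big\|\max_tH_{t,M}\Big\|_p^p\le Cb^4\lambda^{p-1}, \]
and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{shells}}

Take $\delta$ as in Lemma~\ref{thick}. The function
\begin{equation}\label{fejer}
\chi(y)=2\Big(\frac{\sin(y/4b)}{y/4b}\Big)^2=\int_{|\omega|\le1/2b}4b\,(1-2b|\omega|)\,e^{\mathrm i\omega y}\,d\omega
\end{equation}
is nonnegative, and it is at least $1$ on $[-2b,2b]$. The weight in the integral is at most $4b$ and has total mass $2$.

Fix $s\le t$, and let $M$ be the power of two with $M\le t-s+1<2M$. If $|R_t-\delta|\le2b$ and $|R_t-R_s|\le b^2\sqrt{t-s}$, then $|R_s-\delta|\le2b^2\sqrt M$. Therefore
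\begin{equation}\label{split}
\one_{\{\tau=s,\ |R_t-\delta|\le2b\}}\le\one_{\{|R_t-R_s|>b^2\sqrt{t-s}\}}+W_{s,M}\,\chi(R_t-\delta).
\end{equation}

Insert (\ref{fejer}) in the last term, and split the integral at $|\omega|=8b^2/\sqrt M$. For the low frequencies we use the trivial bound
\[ \big|\dens{W_{s,M}\,e^{\mathrm i\omega(R_t-\delta)}}{t}\big|\le\dens{W_{s,M}}{t}=P_{s,t}\dens{W_{s,M}}{s}. \]
If there are any high frequencies, then $M\ge2$, so $t-s\ge M/4$. These frequencies then satisfy the hypothesis of Lemma~\ref{oscillatory}. By Minkowski's inequality,
\begin{equation}\label{lowhigh}
D\dens{W_{s,M}\,\chi(R_t-\delta)}{t}\le64b^3P_{s,t}\,g_{s,M}+D\,\Phi_{s,t},
\end{equation}
where $\Phi_{s,t}\ge0$ and $\|\Phi_{s,t}\|_2\le6n^{-5}\sqrt\lambda$.

Collect the error terms over all pairs $0\le s\le t\le T$, setting
\[ E_1=D\sum_{s\le t}\dens{\one_{\{|R_t-R_s|>b^2\sqrt{t-s}\}}}{t},\qquad E_2=D\sum_{s\le t}\Phi_{s,t}. \]
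There are at most $n^2$ pairs. So $\|E_1\|_1\le2n^{-7}$ by (\ref{offset}), and $\|E_2\|_2\le6n^{-2}\sqrt\lambda$. Each of the sets $\{E_1>\lambda\}$ and $\{E_2>\lambda\}$ thus has measure at most $C/\lambda$.

Outside the set $\Omega$ of Lemma~\ref{obstacle} the odometer vanishes. By (\ref{stopped}), the event $\{\tau>t\}$ contributes nothing to $S_t^\delta f$ there. Summing (\ref{split}) and (\ref{lowhigh}) over $s\le t$, we conclude that
\[ \max_tD\,S_t^\delta f\le64b^3H+E_1+E_2\qquad\text{almost everywhere outside }\Omega . \]
The theorem now follows from Lemmas~\ref{obstacle} and~\ref{thick}. \qed

\section{Maximal Inequalities for Balls}\label{balls}

In section~\ref{reduction} we reduce Theorems~\ref{cross} and~\ref{general} to the choice of a suitable walk. The two walks are constructed in sections~\ref{crosssection} and~\ref{generalsection}. By (\ref{ss}), we may assume throughout that $n$ exceeds a large absolute constant.

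\subsection{From Shells to Balls}\label{reduction}

Put $\alpha=n/q$ and $B(a)=\{z:\|z\|_q^q\le a\}$, so that $|B(a)|=a^\alpha|B(1)|$. Let $A_af$ be the convolution of $f$ with the uniform probability density on $B(a)$. Let $K$ be the probability density on $\R^n$ proportional to $e^{-\|z\|_q^q}$.

\begin{lemma}\label{gamma}
If $\alpha\ge36$ and $|a-\alpha|\le3\sqrt\alpha$, then $1/|B(a)|\le C\sqrt n\,K$ on $B(a)$.
\end{lemma}

\begin{proof}
The integral of $e^{-\|z\|_q^q}$ is $\Gamma(\alpha+1)|B(1)|$. Put $y=a/\alpha-1$, so that $|y|\le\frac12$. For $z\in B(a)$, Stirling's formula gives
\[ \frac1{|B(a)|K(z)}\le\Gamma(\alpha+1)e^aa^{-\alpha}\le C\sqrt\alpha\,e^{\alpha(y-\log(1+y))}\le C\sqrt\alpha\,e^{\alpha y^2}. \]
Since $\alpha y^2\le9$, the result follows.
\end{proof}

The next lemma converts Theorem~\ref{shells} into an estimate for balls whose radii lie in an interval.

\begin{lemma}\label{transfer}
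Consider a walk as in section~\ref{setting}, satisfying (\ref{drift}) with $\psi(y)=\min(|y|^q,b)$, and suppose that $Z_t$ has a density $K_t$. Let $1\le D\le n$ and $\Theta\ge D$. Let $J$ be a closed interval with integer endpoints, contained in $[a_0+D,a_T]\cap[\alpha/2,2\alpha]$. Suppose that whenever $a\in J$ and $|a-a_t|\le D+b$, the inequalities
\begin{equation}\label{domination}
\frac1{|B(a)|}\le\Theta K_t(z),\qquad\max_i|z_i|^q\le b
\end{equation}
hold for all $z\in B(a)$ outside a set of measure at most $n^{-5}|B(a)|$. Then the operator $f\mapsto\sup_{a\in J}A_a|f|$ has weak type constant at most $Cb^7\Theta/D$.
\end{lemma}

\begin{proof}
For $a\in J$ we have $|B(\lceil a\rceil)|\le e^2|B(a)|$, so it is enough to treat the integers in $J$. There are at most $2n$ of them. Let $f$ be a probability density, fix $\lambda>0$, and take $\delta$ from Theorem~\ref{shells}.

Given an integer $a\in J$, we have $a_0+\delta\le a\le a_T+\delta$. By (\ref{steps}) there is a time $t$ with $|a-a_t-\delta|\le b$. Remove from $B(a)$ the set where (\ref{domination}) fails, and also the core $\{\|z\|_q^q\le a-b\}$. The core has relative measure
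\[ (1-b/a)_+^\alpha\le e^{-b/2}\le n^{-10}. \]
At each remaining point, $N(z)=\|z\|_q^q$ and $|N(z)-a_t-\delta|\le2b$. Hence
\[ A_af\le\Theta\,S_t^\delta f+F_a,\qquad F_a\ge0,\quad\|F_a\|_1\le2n^{-5}. \]
By Theorem~\ref{shells} and Markov's inequality for $\sum_aF_a$, the maximum of $A_af$ over the integers in $J$ exceeds $66b^7\Theta\lambda/D+\lambda$ on a set of measure at most $C/\lambda$.
\end{proof}

To pass from an interval of radii to all radii, we use the localization theorem of Naor and Tao \cite[Theorem~1.1]{NT}. For Lebesgue measure and any norm on $\R^n$, it states that
\[ c(B)\le C\Big(1+\sup_{r>0}c_{[r,nr]}(B)\Big), \]
where $c_{[r_1,r_2]}(B)$ is the weak type constant of the maximal operator restricted to radii in $[r_1,r_2]$. By scaling, this constant depends only on $r_2/r_1$. By a union bound, it is subadditive in the interval. Thus if $0<\epsilon\le1$ and $\log(r_2/r_1)\ge\epsilon$, then
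\begin{equation}\label{localize}
c(B)\le C\Big(1+\frac{\log n}\epsilon\,c_{[r_1,r_2]}(B)\Big).
\end{equation}

\subsection{Cross-Polytope}\label{crosssection}

For $q=1$ the dilates of $K$ are exactly the laws of a walk of the required kind. This is the classical self-decomposability of the Laplace distribution.

\begin{proof}[Proof of Theorem~\ref{cross}]
Let $L_r$ be the law with density $(2r)^{-1}e^{-|y|/r}$, whose characteristic function is $\widehat L_r(\omega)=(1+r^2\omega^2)^{-1}$. For real $y\ge0$ put $r_y=e^{y/2n}$. Then
\[ \frac d{dy}\log\widehat L_{r_y}=\frac1n\big(\widehat L_{r_y}-1\big). \]
Let $Z_0$ have density $K$, and take
\[ \kappa_t=\int_{t-1}^tL_{r_y}\,dy,\qquad T=n-1,\qquad b=40\log n,\qquad D=\sqrt n . \]
Integrating the differential equation shows that the coordinates of $Z_t$ have law $L_{r_t}$. So $K_t(z)=r_t^{-n}K(z/r_t)$, where $1\le r_t\le2$. With $\psi(y)=\min(|y|,b)$, we have
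\[ \PP(|Z_{t,1}|>b)\le n^{-20},\qquad|a_t-nr_t|\le1 . \]

To check (\ref{drift}), let $v$ have law $L_r$ with $r_s\le r\le2$. For $y\in\R$ we have $\EE|y+v|=|y|+re^{-|y|/r}$, and hence
\[ \EE|Z_{s,1}+v|-\EE|Z_{s,1}|=\frac r{1+r_s/r}\ge\frac12 . \]
Truncating at $b$ decreases the left side by at most
\[ \EE(|Z_{s,1}|-b/2)_++\EE(|v|-b/2)_+\le4n^{-10}. \]
For $t>s$ the measure $\kappa_t$ is a mixture of such laws $L_r$, so (\ref{drift}) holds.

Let $J=[\lceil1.1n\rceil,\lfloor1.6n\rfloor]$. Since $e^{1/2}>1.6$, this interval lies in $[a_0+D,a_T]$ for large $n$. If $|a-a_t|\le D+b$, then $|a/r_t-n|\le3\sqrt n$. Lemma~\ref{gamma}, rescaled by $r_t$, gives the first inequality of (\ref{domination}) on all of $B(a)$, with $\Theta=C\sqrt n$. It follows that the second inequality fails on a subset of relative measure at most $\Theta n\cdot n^{-20}\le n^{-5}$.

By Lemma~\ref{transfer}, the maximal operator over radii in $J$ has weak type constant at most $Cb^7$. Applying (\ref{localize}) with $\epsilon=1/3$, we obtain $c(B_1^n)\le C(\log n)^8$.
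\end{proof}

\subsection{General Exponents}\label{generalsection}

For other values of $q$ we start the walk from $K$ and run it only for as long as its law stays comparable to $K$. If $q\log n>n^{1/30}$, then Theorem~\ref{general} follows from (\ref{ss}). So assume that $q\log n\le n^{1/30}$, and put
\[ \beta=40\log n,\qquad h=\frac1{2q\beta},\qquad b=\frac{250}{h^2},\qquad T=\Big\lfloor\sqrt{n/\log n}\Big\rfloor,\qquad D=\frac Tb . \]
For large $n$ we have $20\log n\le b\le n$ and $n^{1/3}\le D\le\sqrt\alpha$.

Let $Z_0$ have density $K$, let every $\kappa_t$ be uniform on $\{-h,h\}$, and let $\psi(y)=\min(|y|^q,b)$. Write $\zeta=Z_{0,1}$. Its density is
\[ k(y)=\frac{e^{-|y|^q}}{2\Gamma(1+1/q)}, \]
which is at least $1/(2e)$ on $[-1,1]$. Moreover,
\begin{equation}\label{moments}
\EE|\zeta|^q=1/q,\qquad\EE e^{|\zeta|^q/2}=2^{1/q}\le2 .
\end{equation}

\begin{lemma}\label{generaldrift}
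Condition (\ref{drift}) holds, $|a_0-\alpha|\le1$, and $a_T\ge a_0+2D$.
\end{lemma}

\begin{proof}
We first show that the truncation in $\psi$ is negligible. Let $v$ be uniform on $\{-h,h\}$ and independent of the walk, and let $\zeta'$ denote either $Z_{t,1}$ or $Z_{t,1}+v$. Then $|\zeta'|\le|\zeta|+jh$, where $j-1$ is a Poisson variable of mean at most $1$, independent of $\zeta$. Therefore
\[ |\zeta'|^q\le(1+|\zeta|^q)\,e^{j/2\beta}. \]
By (\ref{moments}), the right side has second moment at most $C$. It can exceed $b$ only if $|\zeta|^q>\beta$ or $j>\beta$, which has probability at most $Cn^{-20}$. By Cauchy--Schwarz,
\begin{equation}\label{truncation} \EE(|\zeta'|^q-b)_+\le Cn^{-10}. \end{equation}
In particular $|a_0-\alpha|\le1$.

The function $G(y)=\EE|y+v|^q-|y|^q$ is nonnegative by convexity, and
\[ \int_{-1}^1G(y)\,dy=\int_0^h\big((1+y)^q-(1-y)^q\big)\,dy\ge h^2. \]
With probability at least $1/e$ the first coordinate has made no jump by time $t$. Hence
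\[ \EE G(Z_{t,1})\ge\frac{h^2}{2e^2}\ge\frac{16}b . \]
Together with (\ref{truncation}), this proves (\ref{drift}).

In a given step the first coordinate jumps exactly once with probability at least $1/(2n)$. By Jensen's inequality, no number of jumps decreases its $q$-th moment. So $n\EE|Z_{t,1}|^q$ increases by at least $8/b$ in each step. Using (\ref{truncation}) again, $a_T-a_0\ge8D-1\ge2D$.
\end{proof}

The next lemma compares the law of the walk with its initial law.

\begin{lemma}\label{stable}
There is a set of $K$-probability at most $n^{-10}$ outside which $K_t\ge e^{-14}K$ for all $t\le T$.
\end{lemma}

\begin{proof}
Define
\[ \rho(y)=\frac{k(y+h)+k(y-h)}{2k(y)}\,\one_{\{|y|^q\le\beta\}} . \]
If $|y|^q\le\beta$, the mean value theorem gives
\[ \big||y\pm h|^q-|y|^q\big|\le hq\beta(1+h)^q\le1 . \]
Thus $0\le\rho\le e$. By the same estimate and (\ref{moments}),
\[ \EE\rho(\zeta)=\PP(|\zeta+v|^q\le\beta)\ge\PP(|\zeta|^q\le\beta-1)\ge1-4n^{-20}. \]
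Hoeffding's inequality now shows that
\begin{equation}\label{hoeffding} \sum_i\rho(z_i)\ge n-10\sqrt{n\log n} \end{equation}
outside a set of $K$-probability at most $n^{-10}$.

Put $\theta=t/n$, so that $\theta\le(n\log n)^{-1/2}$. Counting only paths with at most one jump, we see that the density of $Z_{t,1}$ is at least $e^{-\theta}(1+\theta\rho)k$. Since $\log(1+y)\ge y-y^2/2$ for $y\ge0$, at every $z$ satisfying (\ref{hoeffding}) we have
\[ \log\frac{K_t(z)}{K(z)}\ge-n\theta+\theta\sum_i\rho(z_i)-4n\theta^2\ge-14. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $J=[\lceil a_0+D\rceil,\lfloor a_0+2D\rfloor]$. By Lemma~\ref{generaldrift}, $J\subset[a_0+D,a_T]$, and every $a\in J$ satisfies $|a-\alpha|\le3\sqrt\alpha$. By Lemma~\ref{gamma}, the uniform density on $B(a)$ is at most $C\sqrt n\,K$.

The exceptional set of Lemma~\ref{stable} has $K$-probability at most $n^{-10}$. By (\ref{moments}), so does the set where $\max_i|z_i|^q>b$. Therefore (\ref{domination}) holds with $\Theta=C\sqrt n$ outside a subset of $B(a)$ of relative measure at most $Cn^{-9}\le n^{-5}$. Lemma~\ref{transfer} bounds the weak type constant of $\sup_{a\in J}A_a$ by
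\[ Cb^7\sqrt n/D\le Cb^8\sqrt{\log n}. \]

The ball $B(a)$ has radius $a^{1/q}$. So the logarithms of the radii corresponding to $J$ fill an interval of length at least
\[ \frac{D-2}{2q\alpha}\ge\frac D{4n}. \]
Applying (\ref{localize}) with $\epsilon=D/4n$, we obtain
\[ c(B_q^n)\le C\,\frac{n\log n}D\,b^8\sqrt{\log n}\le C\sqrt n\,b^9(\log n)^2 . \]
Since $b\le C(q\log n)^2$, this is at most $C\sqrt n\,(q\log n)^{20}$.
\end{proof}

\section{Conjectures and Open Problems}

The logarithms in Theorem~\ref{cross} come from several places: the truncation of $\psi$, the sum over the scales $M$, the choice of $p$ in Lemma~\ref{thick}, and the localization (\ref{localize}). None of them corresponds to an example known to us.

\begin{conjecture}
The constants $c(B_1^n)$ are bounded in $n$.
\end{conjecture}

The factor $\sqrt n$ in Theorem~\ref{general} has a single source. Theorem~\ref{shells} allows walks with nearly $n$ steps, but the walk of section~\ref{generalsection} is known to stay comparable to $K$ for only about $\sqrt n$ steps. For $q=1$ the walk follows the dilates of $K$ exactly, and the factor disappears.

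\begin{question}
For $1<q<2$, is $c(B_q^n)$ bounded by a power of $\log n$?
\end{question}

Finally, although Theorem~\ref{general} applies to bodies very close to the cube, it says nothing about the cube itself. Our argument needs the shells to be level sets of a sum over coordinates. It also needs each jump to move that sum by an amount that is not too small. Both properties are lost as $q\to\infty$.

\begin{question}
Is $c(B_\infty^n)\le n^{1/2+o(1)}$?
\end{question}

\end{document}
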